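\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{exam}[theo]{Example}
\def\F{\mathbb F}
\def\E{\mathcal E}
\def\tU{\widetilde U}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\lk}{lk}

\begin{document}
\title{Classification of aspherical small covers by their mod 2 cohomology rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify aspherical small covers up to homeomorphism by means of one cut-and-paste operation on flag spheres. We also show that every graded ring isomorphism between their mod $2$ cohomology rings is induced by a homeomorphism. This extends the classification of real Bott manifolds from the cube to all flag polytopes.
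\end{abstract}
\maketitle

\section{Introduction}

A closed $n$-manifold $M$ is a \emph{small cover} if it carries a locally standard action of $(\mathbb Z/2)^n$ whose orbit space is a simple polytope \cite{DJ}. It is determined by the simplicial sphere $K$ dual to the polytope and an $n$-dimensional space $\Theta$ of linear forms in the face ring $\F[K]$, where $\F=\mathbb Z/2$. One has $H^*(M;\F)=\F[K]/(\Theta)$. The manifold $M$ is aspherical exactly when $K$ is flag \cite{DJS}. The small covers over a cube are the real Bott manifolds.

Kamishima and Masuda \cite{KM} showed that the ring $H^*(M;\F)$ determines a real Bott manifold. Choi, Masuda and Oum \cite{CMO} proved that every isomorphism between such rings is a composite of three elementary operations, each realized by an affine diffeomorphism. For general small covers the ring does not suffice \cite{Ma}. Over which polytopes does it suffice? This is Problem 4.6 of \cite{CMS}. Among flag polytopes, positive answers are known for prisms \cite{CL} and for three-dimensional Pogorelov polytopes \cite{BEMPP}, and for symplectic small covers over a product of two polygons \cite{Ch}.

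We answer the question for all flag polytopes, using an operation that we call a \emph{switch}. It cuts $K$ along a suspension, reglues with the two suspension points exchanged, and adjusts $\Theta$. Two aspherical small covers are \emph{switch equivalent} if their pairs $(K,\Theta)$ are joined, up to isomorphism, by a sequence of switches.

\begin{theo}\label{main}
Let $M$ and $M'$ be small covers, with $M$ aspherical of dimension $n$. The following are equivalent.
\begin{enumerate}[(1)]
\item $M'$ is aspherical and switch equivalent to $M$.
\item $M$ and $M'$ are homeomorphic.
\item $H^*(M;\F)$ and $H^*(M';\F)$ are isomorphic as graded rings.
\end{enumerate}
Moreover, every graded ring isomorphism $H^*(M';\F)\to H^*(M;\F)$ is induced by a homeomorphism $M\to M'$, which can be chosen piecewise linear if $n\le4$.
\end{theo}

Asphericity cannot be dropped, by \cite{Ma}. For $n\le4$ it follows that $M$ and $M'$ are diffeomorphic. For real Bott manifolds, Bieberbach's theorem makes the homeomorphism homotopic to an affine diffeomorphism, which gives back the rigidity statement of \cite{CMO}. We do not know whether a diffeomorphism exists in general for $n\ge5$.

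\begin{coro}\label{cor}
Suppose that $K$ cannot be disconnected by deleting two non-adjacent vertices and some of their common neighbors. Then the homeomorphism in Theorem~\ref{main} can be chosen weakly equivariant. This applies whenever $n\ge3$ and $K$ has no induced $4$-circuit.
\end{coro}

Fan, Ma and Wang \cite{FMW} obtained a conclusion of this kind for topological toric manifolds over flag spheres satisfying their separable circuit condition. The complex analogue of Theorem~\ref{main} is false, even over cubes \cite{FGIL}.

The effect of a switch on $K$ is a version of the puzzle-move of Bosio \cite{Bo}, who used it to produce diffeomorphic moment-angle manifolds. The eigen-spaces in Section~\ref{s:pure} come from \cite{CMO}. Their decomposition there is an algebraic counterpart of the description of the cohomology of small covers by induced subcomplexes; see \cite{CC}. Our main task is to show that switches account for all ring isomorphisms.

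Sections~\ref{s:ring} and~\ref{s:switch} describe the ring and the operation. Section~\ref{s:homeo} realizes switches by homeomorphisms. Section~\ref{s:pure} compares two presentations of one ring, one quadratic relation at a time. Relations interfere with each other only around certain codimension two subcomplexes, which are introduced in Section~\ref{s:spine} and treated in Sections~\ref{s:polygon} and~\ref{s:along}. Section~\ref{s:iso} completes the proof.

\section{Small covers and their cohomology rings}\label{s:ring}

The case $n=1$ is trivial, so let $n\ge2$. All coefficients are in $\F$. For a simplicial complex $K$, let $S_K$ be the polynomial ring with a variable $e_i$ for each vertex, and let $J_K$ be the Stanley--Reisner ideal. We identify a linear form with its support, and a set of vertices with the subcomplex it induces. We write $N[B]$ for a vertex set $B$ together with its neighbors. The \emph{common link} of some vertices is the set of their common neighbors. The words \emph{pair} and \emph{triple} mean two and three pairwise non-adjacent vertices.

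Fix a graded algebra $A$. Put $V=A_1$, $I=\ker(\Sym V\to A)$ and $R=I_2$.

\begin{defi}
A \emph{presentation} of $A$ is a flag $\F$-homology $(n-1)$-sphere $K$ with a class $v_i\in V$ for each vertex, such that the linear relations among the $v_i$ form an $n$-dimensional space $\Theta$, and $e_i\mapsto v_i$ induces an isomorphism $S_K/(J_K,\Theta)\cong A$.
\end{defi}

For a vertex set $X$ we put $[X]=\sum_{i\in X}v_i$ and call $X$ a \emph{lift} of $[X]$. The span of the $v_i$ with $i\in X$ is denoted by $V_X$.

We recall some standard facts \cite[Chapters II and III]{St}. The space $\Theta$ has a basis that is a regular sequence on $\F[K]$, and it restricts isomorphically to the linear forms on each facet. The algebra $A$ satisfies Poincar\'e duality with $A_n=\F$. It is spanned by the monomials $v_\sigma=\prod_{i\in\sigma}v_i$ of the faces, all of which are nonzero. The ideal $J_K$ is free over $\Sym\Theta$, and $I=J_K/\Theta J_K$. Thus the products $v_iv_j$ of the pairs form a basis of $R\cong(J_K)_2$, and the kernel of $V\otimes R\to\Sym^3V$ is spanned by the elements
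\begin{equation}\label{syz}
v_k\otimes v_iv_j+v_j\otimes v_iv_k\qquad(\{i,j\},\ \{i,k\}\text{ pairs}).
\end{equation}
The formula for $I$ holds for every small cover, so $I$ is generated by quadrics if and only if $K$ is flag. Hence (3) in Theorem~\ref{main} forces $M'$ to be aspherical.

\begin{lemm}\label{basic}
\begin{enumerate}[(i)]
\item For a face $\sigma$, the ideal $\Ann(v_\sigma)$ is generated by the $v_j$ with $\sigma\cup\{j\}\notin K$.
\item If $B$ is connected, then $x\in V$ kills $V_B$ if and only if $x$ has a lift that misses $N[B]$.
\item The non-neighbors of a vertex $i$ form a nonempty connected set. Their classes are a basis of $V\cap\Ann(v_i)$.
\end{enumerate}
\end{lemm}

\begin{proof}
The quotient by the $v_j$ in (i) is the corresponding algebra for $\lk\sigma$. It satisfies Poincar\'e duality and maps onto $A/\Ann(v_\sigma)$ without killing the top class. This proves (i). A lift that misses a facet is unique, and adjacent vertices lie in a common facet, so (ii) follows. Part (iii) follows from (i) and Alexander duality.
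\end{proof}

\section{The switch operation}\label{s:switch}

Let $\{a,c\}$ be a pair. A \emph{cut} with \emph{poles} $a,c$ is a partition of the other vertices into sets $L,U_1,U_2$, where $L$ lies in the common link of $a$ and $c$, and no edge joins $U_1$ to $U_2$.

\begin{defi}
Suppose that $\xi\in\Theta$ contains $a$ and $c$ and misses $L$. Put $x_r=[\xi\cap U_r]$, so that $v_a+v_c=x_1+x_2$. The \emph{switch} exchanges $a$ and $c$ in all edges from a pole to $U_2$, takes the flag complex of the new graph, and adds $x_2$ to both $v_a$ and $v_c$.
\end{defi}

Interchanging $U_1$ and $U_2$ only exchanges the names of the new poles. If one of them is empty, the switch is \emph{trivial}. The data of a switch involve the poles only through their common link and the sum $v_a+v_c$. So they remain valid after any switch with the same poles. Repeating a switch undoes it.

Old and new pairs correspond bijectively: exchange $a$ and $c$ when the other vertex lies in $U_2$. The products that change do so by the rules
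\begin{equation}\label{new}
v_av_c\mapsto v_av_c+x_1x_2,\qquad v_av_j\mapsto(v_a+x_{3-r})v_j\quad(j\in U_r),
\end{equation}
and the same rule with $c$ in place of $a$.

\begin{lemm}\label{switch}
A switch turns a presentation of $A$ into a presentation of $A$. In any cut, each component of $U_1$ or $U_2$ contains a neighbor of each pole.
\end{lemm}

\begin{proof}
By \eqref{new}, the new products are again a basis of $R$. So the new face ring modulo the new relations is $A$. The face numbers are unchanged, so comparison of Hilbert series shows that the new relations form a regular sequence. The new face ring is therefore Gorenstein with $h_n\ne0$, and the complex is a homology sphere \cite[Theorem II.5.1]{St}.

Suppose that a component $C$ contains no neighbor of $a$. By Lemma~\ref{basic}(iii), all its vertices are neighbors of $c$. Then the link of any vertex of $C$ is a cone with apex $c$, which is impossible.
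\end{proof}

\begin{exam}
For a real Bott manifold, $K$ is the boundary of a cross-polytope, and the pairs have classes $y_j$ and $y_j+\alpha_j$. The operation (Op2) of \cite{CMO} is a trivial switch. If $\alpha_\ell=\alpha_m$, take the $\ell$-th pair as poles and the two vertices of the $m$-th pair as $U_1$ and $U_2$. This switch is (Op3).
\end{exam}

\section{Homeomorphisms}\label{s:homeo}

Let $M,M'$ be aspherical small covers with spheres $K,K'$, and let $\varphi\colon H^*(M')\to A=H^*(M)$ be a graded ring isomorphism. Through $\varphi$, both $K$ and $K'$ are presentations of $A$.

\begin{prop}\label{real}
If switches transform the presentation $K$ into $K'$, then $\varphi$ is induced by a homeomorphism, which is piecewise linear if $n\le4$.
\end{prop}

\begin{proof}
Let $W$ be the right-angled Coxeter group of a presentation. Linear forms are characters of $W$, and we let $\pi$ be the intersection of the kernels of the elements of $\Theta$. For a small cover, $\pi$ is the fundamental group and $e_i$ restricts to $v_i$ \cite{DJ}.

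Consider one switch. Then $W=W_1*_{W_0}W_2$, where $W_0$ is generated by $L\cup\{a,c\}$, and $W_r$ by $W_0$ and $U_r$. The new group $W^*$ is obtained by changing the amalgamation by the exchange of $a$ and $c$. Let a superscript $\xi$ denote the kernel of $\xi$. We have
\[
W^\xi=W_1^\xi*_{W_0^\xi}W_2^\xi,\qquad W_0^\xi=\langle ac\rangle\times\langle L\rangle .
\]
On $W_0^\xi$ the exchange agrees with conjugation by $a$. Hence the identity of $W_1^\xi$ and conjugation by $a$ on $W_2^\xi$ define an isomorphism $\Phi\colon W^\xi\to(W^*)^\xi$.

The new character $e_a$ pulls back to $e_a$ on $W_1^\xi$ and to $e_c$ on $W_2^\xi$, that is, to $e_a+(\xi\cap U_2)$. The same holds with $a$ and $c$ exchanged, and every other $e_i$ pulls back to $e_i$. So $\Phi$ restricts to an isomorphism of the groups $\pi$ that is compatible with the classes in $V$. Composing these isomorphisms gives a homotopy equivalence $M\to M'$ that induces $\varphi$.

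The group $\pi$ acts properly and cocompactly by isometries on the CAT(0) Davis complex \cite{Da}. Bartels and L\"uck \cite{BL} proved that a homotopy equivalence between closed aspherical manifolds of dimension at least $5$ with such a fundamental group is homotopic to a homeomorphism. This settles $n\ge5$.

Let $n\le4$, and suppose inductively that $K$ is a PL sphere. We first reduce to the case where $L$ is an $(n-3)$-sphere. The sum of the facets that meet $U_2$ has boundary $\{a,c\}*z$ for an $(n-3)$-cycle $z$ in $L$. Since $n-3\le1$ and $L$ is flag, $z$ is homologous in $L$ to a sum of induced $(n-3)$-spheres $Z_s$. Each $\{a,c\}*Z_s$ cuts $K$ into two PL balls, and so defines a switch with the relation $\xi$. A vertex outside $L\cup\{a,c\}$ lies in $U_2$ or not according to the parity of the number of chosen balls that contain it. Hence these switches compose to the given one, up to the names of the poles.

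When $L$ is a sphere, the new complex is again a PL sphere. The dual cell of $K$ is cut into two pieces along $[-1,1]\times P_L$, where $P_L$ is the dual cell of $L$. The switch reglues the pieces by the reflection of $[-1,1]$. In the orbifold double covers defined by $\xi$, the pieces meet along $S^1\times P_L$ and are reglued by a reflection of $S^1$. The deck transformation of the second piece restricts to another reflection of $S^1$. The composite is a rotation, which can be undone in a collar while preserving the mirrors. This gives a PL homeomorphism of the double covers. On each $W_r^\xi$ it induces $\Phi$ up to conjugation, so it has the same effect on characters. It therefore lifts to the required homeomorphism.
\end{proof}

\section{Pure products}\label{s:pure}

From now on $K'$ is a fixed presentation of $A$, with relations $\Theta'$, and $K$ is a presentation that we modify by switches. A vertex $w$ of $K'$ and its class are denoted by the same letter. Differentiation by $e_w$ on $J_{K'}$ induces a $\Sym V$-linear map $\partial_w\colon I\to A$ of degree $-1$.

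For $\alpha\in V$, let $\E(\alpha)$ be the space of $x\in V$ with $x^2=\alpha x$ in $A$. The map $x\mapsto x(x+\alpha)$ from $\E(\alpha)$ to $R$ is linear, with kernel $\langle\alpha\rangle$.

\begin{lemm}\label{dec}
Let $x\in\E(\alpha)$ and $q=x(x+\alpha)\in R$. The preimage of $q$ in $J_{K'}$ is uniquely a sum $\sum_\omega X_\omega Y_\omega$, where the $\omega$ are distinct lifts of $\alpha$ in $K'$, and $\omega=X_\omega\sqcup Y_\omega$ is a partition into nonempty sets with no edge between them. Moreover, modulo $\alpha$,
\[
x\equiv\sum_\omega[X_\omega],\qquad\partial_wq\equiv\sum_{\omega\ni w}[X_\omega].
\]
\end{lemm}

\begin{proof}
Let $\Sq$ be the derivation of $S_{K'}$ that squares linear forms. Fix a lift $\tilde\alpha$ of $\alpha$ and put $d=\Sq+\tilde\alpha$. Then $d^2=0$, and $d$ preserves $J_{K'}$ and the ideal $(\Theta')$. Let $\mathcal Q$ be the space of quadrics $Q\in J_{K'}$ with $dQ\in\Theta'J_{K'}$. It contains the preimage of $q$, because $dq=0$ in $\Sym V$.

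For a basis $(\theta_r)$ of $\Theta'$, freeness gives a unique expression $dQ=\sum_r\theta_rT_rQ$. Applying $d$ yields $\sum_r\theta_r(\theta_rT_rQ+dT_rQ)=0$. By freeness again,
\[
\theta_rT_rQ+dT_rQ=\sum_s\theta_sP_{rs},\qquad P_{rs}=P_{sr}\in J_{K'},\quad P_{rr}=0 .
\]
Thus the $T_r$ are commuting idempotents on $\mathcal Q$. Their joint eigenvectors are the solutions of $\Sq Q=\omega Q$, with $\omega$ a lift of $\alpha$.

View such a square-free quadric $Q$ as a graph. The coefficients of $e_i^2e_j$ show that the graph lies on $\omega$. Those of $e_ie_je_k$ show that any three vertices of $\omega$ span an even number of its edges. So it is complete bipartite on $\omega$, that is, $Q=X_\omega Y_\omega$. Conversely, every such product is an eigenvector. The congruences follow, since $[Y_\omega]=[X_\omega]+\alpha$.
\end{proof}

The number of terms is the \emph{length} of $q$. A product $xy\in R$ of length one is \emph{pure}. It then comes from $XY\in J_{K'}$ for lifts $X,Y$ of $x,y$, and
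\begin{equation}\label{pure}
\partial_w(xy)=X(w)\,y+Y(w)\,x,
\end{equation}
where $X(w)$ is the coefficient of $e_w$ in $X$. A pair $\{i,j\}$ of $K$ is \emph{pure} if $v_iv_j$ is pure. A triple $\{i,j,k\}$ is \emph{bad} if $\partial_w(v_iv_jv_k)=v_k\partial_w(v_iv_j)$ is nonzero for some $w$. By \eqref{pure}, a bad triple contains no pure pair.

\begin{lemm}\label{lifts}
Let $B,B'$ be connected vertex sets of $K$ such that $\{i,j\}$ is a pure pair for all $i\in B$ and $j\in B'$. Then the lift of $v_i$ in $v_iv_j$ does not depend on $j$, and the lift of $v_j$ does not depend on $i$. Hence all nonzero products of elements of $V_B$ and $V_{B'}$ are pure.
\end{lemm}

\begin{proof}
Let $j,k\in B'$ be adjacent, and let $X$ be the lift of $v_i$ in either $v_iv_j$ or $v_iv_k$. By \eqref{pure}, $\partial_w(v_iv_jv_k)=X(w)v_jv_k$. Since $v_jv_k\neq0$, the two lifts agree.
\end{proof}

\begin{lemm}\label{reduce}
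If an impure pair $\{a,c\}$ lies in no bad triple, then some sequence of switches with poles $a,c$ lowers its length.
\end{lemm}

\begin{proof}
Put $\alpha=v_a+v_c$. Let $\Delta$ be the common link of $a,c$, and let $U$ be the set of vertices outside $\Delta\cup\{a,c\}$. Define
\[
G=\{z\in\E(\alpha)\mid v_kz\in v_k\langle v_a,v_c\rangle\text{ for all }k\in U\}.
\]

\emph{Step 1: $z=\partial_w(v_av_c)$ lies in $G$.} We have $z\in\E(\alpha)$ by Lemma~\ref{dec}. If $k$ is adjacent to neither pole, then $v_kz=0$ by hypothesis. If $k$ is adjacent to $c$ only, then $v_kz=v_c\partial_w(v_av_k)$ is killed by $\Ann(v_k)+\Ann(v_c)=\Ann(v_kv_c)$. By Poincar\'e duality it is a multiple of $v_kv_c$. The remaining case is symmetric.

\emph{Step 2: $G$ is spanned by $\alpha$ and elements $[X]\in G$, where $X\sqcup Y$ is a lift of $\alpha$ in $K$ with no edge between $X$ and $Y$.} Define $\partial_j$ for the vertices $j$ of $K$ in the same way as $\partial_w$. Given $z\in G$ and $k\in U$, write $z=z'+z''$ with $v_kz'=0$ and $z''\in\langle v_a,v_c\rangle$. Lemma~\ref{basic} gives $\partial_j(v_kz')\in\langle v_k,z'\rangle$, so
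\[
v_k\,\partial_j(z'(z'+\alpha))=(z'+\alpha)\,\partial_j(v_kz')\in\langle\alpha v_k\rangle .
\]
Also $\partial_j(z''(z''+\alpha))\in\langle v_a,v_c\rangle$. Thus $G$ is stable under the maps $z\mapsto\partial_j(z(z+\alpha))$. By Lemma~\ref{dec} applied to $K$, these maps generate the projections of $\E(\alpha)/\langle\alpha\rangle$ onto the summands indexed by $\omega$. The claim follows.

\emph{Step 3: such a class $[X]$ lies in $\langle v_a,v_c\rangle$ or is the class $x_2$ of a switch with poles $a,c$.} Write $X\sqcup Y=e_a+e_c+\xi$ with $\xi\in\Theta$. We may assume $\xi\ne0$.

For $k\in U$, the set $X$ agrees on $N[k]\setminus\{a,c\}$ with some $\eta\in\Theta$. Every vertex or edge of $U$ lies in a facet that avoids both poles. Such a facet misses $X$ or $Y$. Hence $\eta$ is constant on each component $C$ of $U$, and it equals $0$ or $\xi$. The set $N[C]\setminus\{a,c\}$ misses $X$ if $\eta=0$, and misses $Y$ if $\eta=\xi$.

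Suppose that $a\notin\xi$. Exchanging $X$ and $Y$ if necessary, let $a\in Y$. Then $X\subseteq U\cup\{c\}$. If $X$ met a component $C$, we would have $\eta=\xi$ on $C$. By Lemma~\ref{switch}, some facet contains $a$ and meets $C$. That facet would miss $\xi$, which is impossible. So $X\subseteq\{c\}$. The case $c\notin\xi$ is the same.

If $a,c\in\xi$, let $U_2$ be the union of $X$ and the components with $\eta=\xi$. Let $U_1$ be the union of $Y$ and the other components, and put $L=\Delta\setminus\xi$. This is a switch with $x_2=[X]$.

\emph{Step 4.} The product $v_av_c$ has at least two terms in $K'$. Choose $w$ in exactly one of two of the sets $\omega$. Modulo $\alpha$, both $z=\partial_w(v_av_c)$ and $z+v_a$ are proper nonempty subsums of $v_a\equiv\sum[X_\omega]$. By Steps 1--3, one of them is congruent to $v_a$ plus a sum of classes $x_2$. Performing those switches lowers the length.
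\end{proof}

Given a switch, call a vertex $j\in U_r$ \emph{safe} if it forms a pure pair with every vertex of $U_{3-r}$.

\begin{lemm}\label{safe}
A pure pair consisting of a pole and a safe vertex corresponds to a pure pair after the switch. The new bad triples that contain a safe vertex or contain no pole inject into the old ones of this kind, by a map that changes only poles.
\end{lemm}

\begin{proof}
Let $j\in U_1$ be safe and not adjacent to $a$. The set $U_2\cup\{a\}$ is connected by Lemma~\ref{switch}. So the first claim follows from Lemma~\ref{lifts} and \eqref{new}.

Consider a new triple $\{a,j,k\}$. If $k\in U_2$, it contains a pure pair and is not bad. If $k\in U_1$, the value of $\partial_w$ on it changes by $v_k\partial_w(v_jx_2)$, which is zero by \eqref{pure}. If $k=c$, the value changes by $x_1\partial_w(v_jx_2)$. This is zero because $x_1$ kills $V_{U_2}$ and $x_1v_j=(v_a+v_c+x_2)v_j=0$. The other cases are symmetric.
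\end{proof}

\section{Spines}\label{s:spine}

\begin{defi}
A \emph{spine} is a vertex set $Z$ that induces a closed strongly connected pseudomanifold of dimension $n-3$ and has at least three common neighbors. We write $F$ for the set of its common neighbors. For $n=2$, the empty set is the only spine.
\end{defi}

\begin{lemm}\label{spine}
If the common link of three vertices contains a nonzero $(n-3)$-cycle, then it is a spine. For a spine $Z$, the set $F$ has a cyclic order with the following properties.
\begin{enumerate}[(i)]
\item Only consecutive vertices of $F$ can be adjacent.
\item The vertices outside $Z\cup F$ split into nonempty connected sets, called \emph{lunes}. There is one lune $U$ for any consecutive non-adjacent $a,c\in F$, its \emph{ends}, and $N[U]=U\cup\{a,c\}\cup Z$.
\item For each facet $\tau$ of $Z$, the circuit $\lk\tau$ passes through $F$ and the lunes in this order.
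\end{enumerate}
\end{lemm}

\begin{proof}
A ridge lies in only two facets, so the common link has dimension $n-3$. The link of a face with $n-3$ vertices is a $2$-sphere and contains no $K_{3,3}$. So such a face lies in at most two top faces of the common link. Hence the cycle contains a closed strongly connected pseudomanifold $z$. Let $Z$ be its vertex set and $F$ the set of common neighbors of $Z$.

Call the ridges $\tau\cup\{a\}$, for $\tau$ a facet of $z$ and $a\in F$, \emph{walls}. The walls divide the facets of $K$ into \emph{regions}, each connected through the other ridges. For $a\ne b$ in $F$, the walls at $a$ and $b$ form a cycle, which bounds in $K$. So the $|F|$ arcs into which $F$ cuts $\lk\tau$ lie in different regions.

Suppose that facets $\tau_0\cup\{p\}$ and $\tau_0\cup\{p'\}$ of $z$ are adjacent. The paths $p,a,p'$ with $a\in F$ cut the $2$-sphere $\lk\tau_0$ into $|F|$ discs. These discs match the arcs for the two facets. It follows that there are exactly $|F|$ regions, with a cyclic order independent of $\tau$.

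The facets containing a given face are connected through ridges containing it. So a face in no wall lies in a single region, and $a\in F$ lies in exactly two. A face of $Z$ outside $z$ would lie in a single region containing all of $F$, which is impossible. Thus $Z$ induces $z$.

If consecutive $a,c$ are adjacent, their region consists of the facets $\tau\cup\{a,c\}$. Otherwise every facet and every non-wall ridge of the region has a vertex outside $Z\cup F$, and these vertices form a connected set. This proves (i)--(iii). No vertex outside $Z$ is adjacent to three vertices of $F$, so the common link is $Z$.
\end{proof}

For a pair $a,c\in F$, the other vertices outside $Z$ form two connected sets with no edge between them. We call these the \emph{sides} with ends $a,c$. A switch is \emph{along $Z$} if $L=Z$ and $U_1,U_2$ are sides. Its relation lies in the space $\Theta_Z$ of relations that miss $Z$, which has dimension at most $2$. Such a switch preserves $Z$, $F$, the lunes and $\dim\Theta_Z$. We call $Z$ a \emph{surface spine} if $\dim\Theta_Z=2$.

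Two pairs \emph{cross at $Z$} if their four vertices alternate in $F$ and $F$ does not induce a $4$-circuit. If $\{a,c\}$ is crossed at $Z$, its common link is $Z$ or a cone over $Z$. Then $Z$ is the only spine in that common link, and every nontrivial switch with poles $a,c$ is along $Z$.

The \emph{support} of $t\in A_2$ is the set of faces $\tau$ with $n-2$ vertices such that $tv_\tau\ne0$. It determines $t$.

\begin{lemm}\label{support}
If $t\neq0$ has support in the common link of three vertices, then that common link is a surface spine, and the support is the set of its facets. In particular, the common link of a bad triple is a surface spine.
\end{lemm}

\begin{proof}
Let $\tau_0$ have $n-3$ vertices, and let $\xi\in\Theta$ miss $\tau_0$. Since $tv_{\tau_0}[\xi]=0$, the set $\xi$ contains an even number of the vertices $u$ with $\tau_0\cup\{u\}$ in the support. There are at most two such $u$. There cannot be exactly one, since $\xi$ can be chosen to contain it. So the support is a cycle, and a relation that misses one of its facets misses the adjacent ones. Now apply Lemma~\ref{spine}.

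For a bad triple take $t=\partial_w(v_iv_jv_k)$. It is a multiple of each of the three classes, and is killed by each.
\end{proof}

\begin{lemm}\label{cross}
In a cut with poles $a,c$, let $j\in U_1$ and $u\in U_2$ form an impure pair, and suppose that $j$ is not adjacent to both poles. Then $\{j,u\}$ crosses $\{a,c\}$ at a spine contained in $L$.
\end{lemm}

\begin{proof}
By Lemma~\ref{reduce}, the pair $\{j,u\}$ lies in a bad triple or is the pair of poles of a nontrivial switch. By Lemma~\ref{support} or Alexander duality, some subset of its common link has $\widetilde H_{n-3}\neq0$. That common link lies in $L$ together with at most one pole. The subset is not a cone, so it lies in $L$.

By Lemma~\ref{spine} there is a spine $Z\subseteq L$ with $a,c,j,u\in F$. A side that contains two vertices of $F$ is connected and misses the common link of its ends. So $j$ and $u$ lie on different sides. Finally, $F$ is not a $4$-circuit, by the hypothesis on $j$.
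\end{proof}

In particular, in a switch along $Z$, every vertex of a lune that is not adjacent to both poles is safe. By Lemma~\ref{safe}:
\begin{equation}\label{outside}
\parbox{0.83\textwidth}{Switches along $Z$ increase neither the number of impure pairs not contained in $F$ nor the number of bad triples not contained in $F$.}
\end{equation}

\begin{lemm}\label{fix}
Suppose that there is no bad triple and that no impure pair crosses $\{a,c\}$. Then switches with poles $a,c$ make $\{a,c\}$ pure, create no bad triple, and carry all other pure pairs to pure pairs.
\end{lemm}

\begin{proof}
In any switch with these poles, every vertex not adjacent to both poles is safe, by Lemma~\ref{cross}. The pairs that cross $\{a,c\}$ are determined by $K\setminus\{a,c\}$ and the common link, so they do not change. Apply Lemmas~\ref{safe} and~\ref{reduce} repeatedly.
\end{proof}

\section{Polygons}\label{s:polygon}

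Let $H$ be a nondegenerate symmetric bilinear space over $\F$ of dimension $m-2\ge1$. A \emph{polygon} in $H$ is a cyclic sequence of $m$ vectors, its vertices, in which consecutive vertices pair to $1$ and all other distinct vertices pair to $0$.

Any $m-2$ consecutive vertices form a basis. So there are three nonzero relations. Each vertex is missed by exactly one of them, its \emph{color}, and neighbors have different colors. A switch takes non-adjacent poles $a,c$, a relation $\xi$ containing both, and an arc $B$ between them. It reverses $B$ and adds $[\xi\cap B]$ to both poles. A suitable $\xi$ always exists.

\begin{lemm}\label{polygon}
Let $C,C'$ be polygons in $H$, and mark some of their common vertices. Then switches with unmarked poles transform $C$ into $C'$.
\end{lemm}

\begin{proof}
Call unmarked vertices \emph{free}, and call an edge free if both its ends are. We use induction on $m$ and then on the number of free vertices. We may switch both polygons. A \emph{block} is a maximal arc of marked vertices, and its \emph{ends} are the free vertices next to it. If a block spans $H$, then $C=C'$. Otherwise each block is orthogonal to the opposite arc between its ends. It spans a nondegenerate subspace exactly when its ends have different colors.

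\emph{Case 1: some block $B$ is nondegenerate.} Delete $B$ and project to $B^\perp$. The two ends now pair to $1$, so we obtain a polygon $C/B$ with a distinguished free edge $g$. Likewise we obtain $C'/B$ and $g'$. Switches of $C/B$ lift to $C$, so by induction we may assume $C/B=C'/B$.

If this polygon is a triangle, its vectors are equal and we may take $g=g'$. Otherwise, if $g\ne g'$, at most one switch, applied to both polygons, arranges that $g=ea$ and $g'=ab$ are adjacent edges. The switch of $C$ with poles $e,b$ and the relation missing $a$ changes the poles only by an element of the span of $B$. It leaves $C/B$ unchanged and moves $B$ from $g$ to $g'$. Now $C$ and $C'$ differ at most in the direction of $B$, and a switch at the ends of $B$ corrects this.

In the remaining cases all blocks are degenerate. It suffices to make one free vertex $w$ of $C'$ a vertex of $C$. Let $X$ be the set of vertices of $C$ that pair to $1$ with $w$. This set determines $w$, and it meets every relation evenly.

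\emph{Case 2: there is no free edge.} All free vertices have the same color $\xi_0$. Choose any free $w$. After at most two switches, its two marked neighbors are the neighbors of a free vertex $a$ of $C$. Then $w+v_a$ is orthogonal to all marked vertices.

For each free $c\ne a$, let $h_c$ be the sum of the vertices of $\xi_0$ on an arc from $a$ to $c$. It pairs nontrivially only with $a$ and $c$. So $w+v_a$ is a sum of vectors $h_c$. Switching twice at $a,c$, once with each relation other than $\xi_0$, restores the order and adds $h_c$ to both poles. Hence we can reach $v_a=w$.

\emph{Case 3: there is a free edge.} Both polygons have the same number of free edges. Choose $w$ with one free neighbor and, if there are marked vertices, one marked neighbor $s$. Then $s$ is the only marked vertex in $X$.

A switch changes the membership of both poles in $X$ if $|X\cap\xi\cap B|$ is odd, and otherwise leaves $X$ unchanged. If $|X\cap\xi|\ge4$, choose three successive elements of $X\cap\xi$ whose outer two are free. A switch removes those two from $X$. So we may assume $|X\cap\xi|\le2$ for every $\xi$. Then $X$ consists of two vertices of one color, or of three vertices of different colors.

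If nothing is marked, let $s$ be any element of $X$. Orient $C$ so that $a=s+1$ is free. If $X=\{s,y,y'\}$ in this order and $y\ne a$, switch at $a,y'$ with the relation missing $s$. In all cases we reach $X\setminus\{a\}=\{s,y\}$, where $y$ and $a$ have different colors.

If $y+1$ is marked, walk from $y$ to the other end of the block of $s$. That end has the color of $a$. The two ends of each block have the same color, so we meet a free edge $f,f+1$ on the way. The switch at $y,f+1$ keeps $X$ and gives $y$ a free successor.

Now, unless $y=a+1$ or $y+1=s$, switch at $a,y+1$ with the relation missing $y$. This keeps $X$ and moves $y$ to $a+1$. We end with $X\setminus\{b\}=\{b-1,b+1\}$ for a free vertex $b$. Then $w+v_b$ pairs nontrivially with at most one vertex, so $w=v_b$.
\end{proof}

\section{Switches along a spine}\label{s:along}

\begin{prop}\label{along}
For every spine $Z$, there is a sequence of switches along $Z$ after which $F$ contains neither a bad triple nor two crossing impure pairs.
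\end{prop}

We first treat a surface spine $Z$. For $a\in F$, let $\xi_a$ be the nonzero element of $\Theta_Z$ that misses $a$; we call it the color of $a$. Adjacent vertices of $F$ have different colors. Let $O$ be the span of the classes of the vertices outside $Z$. Let $\bar O=\F^F/(\Theta_Z|_F)$ be its quotient by the span of the lunes.

\begin{lemm}\label{thom}
There is $t\in A_2$ whose support is the set of facets of $Z$, and $O=V\cap\Ann(t)$. Moreover:
\begin{enumerate}[(i)]
\item $v_a[\xi_a\cap B]=t$ if $B$ is a side with end $a$, or a vertex of $F$ adjacent to $a$.
\item If $x\in O$ kills the lunes with end $a$, then $xv_a\in\{0,t\}$.
\item $t\in xV$ if $x\in O$ has nonzero image in $\bar O$, or if $x\in O$ is nonzero and kills all lunes.
\end{enumerate}
\end{lemm}

\begin{proof}
The neighbors of $a$ outside $Z$ form two sets $B^\pm$, one in each direction, with no edge between them. The element $t=v_a[\xi_a\cap B^+]=v_a[\xi_a\cap B^-]$ is killed by $v_u$ for all $u\notin Z\cup\{a\}$. It is also killed by $v_a$, which is a sum of such classes. Lemma~\ref{spine}(iii) now gives its support, and (i) follows. If $xt=0$, take a lift of $x$ that misses one facet of $Z$. Multiplying $xt$ by the monomials of the ridges of $Z$ shows that the lift misses all of $Z$. So $x\in O$.

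A \emph{sector} consists of two consecutive vertices of $F$ and their lune, if any. Fix a lift of $x\in O$ that misses $Z$. If $x$ kills the lune of a sector, this lift agrees on the sector with a unique $\eta\in\Theta_Z$. By (i), $xv_a$ is $t$ if the elements $\eta$ of the two sectors at $a$ differ, and is $0$ otherwise. If all the $\eta$ agree, then $x=0$. This proves (ii) and the second case of (iii).

A functional $h$ on $\bar O$ satisfies $\sum_{a\in F}h(v_a)\xi_a=0$. So we can prescribe an $\eta$ on each sector, with jump $h(v_a)\xi_a$ at $a$. This defines $y\in O$ with $xy=h(x)t$ for all $x\in O$, which proves the first case of (iii).
\end{proof}

\begin{lemm}\label{match}
Let $Z$ be a surface spine such that $|F|\ge5$ or $F$ contains a triple. After switches along $Z$, the set $F$ contains no bad triple, and all pairs of non-consecutive vertices of $F$ are pure.
\end{lemm}

\begin{proof}
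For a lune $U$, let $U^\circ$ be the other side with the same ends. No vertex of $U^\circ$ is adjacent to both ends. By Lemma~\ref{cross}, all pairs between $U$ and $U^\circ$ are pure. Let $\tU$ and $\tU^\circ$ be the unions of the lifts in $K'$ given by Lemma~\ref{lifts}. They are disjoint, with no edge between them. By Lemma~\ref{basic}, $V_U$ and $V_{U^\circ}$ are each other's annihilators in $V$. It follows that $\tU$ is a basis of $V_U$ and $\tU^\circ$ is a basis of $V_{U^\circ}$. For distinct lunes we have $\tU_2\subseteq\tU_1^\circ$.

Let $\Omega$ be the set of vertices of $K'$ whose classes lie in $O$. Every face $\tau'$ in the support of $t$ in $K'$ misses $\Omega$. By Lemma~\ref{thom}(i), the circuit $\lk\tau'$ meets every $\tU$ and every $\tU^\circ$. If $w\in\Omega$ and $t\in wV$, then $w\in\lk\tau'$.

\emph{Step 1: the support of $t$ in $K'$ lies in the common link of three vertices.}

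Suppose first that $|F|\ge4$. We claim that $F$ contains pairs $\{a,b\}$ and $\{a,c\}$ such that, in $\bar O$, the class of $a$ is nonzero and those of $b,c$ are independent. If some class of $F$ vanishes, all other vertices have one color, and any three of them will do. So let all classes be nonzero. If $F$ contains a triple, its three classes are not all equal, since otherwise $\Theta_Z$ would miss a fourth vertex. If $F$ contains no triple, then $|F|\ge5$ and no two classes are equal, since otherwise the remaining vertices would have one color. The claim follows.

Fix a facet $\tau$ of $Z$. Define $p\colon V\to\bar O$ by taking a lift that misses $\tau$ and restricting it to $F$. Then $\Sym^2p$ kills the product of every pair not contained in $F$. By \eqref{syz}, the map $1\otimes\Sym^2p$ sends the kernel of $V\otimes R\to\Sym^3V$ into $O\otimes\Sym^2\bar O$. By the claim, the further image in $\bar O\otimes\Sym^2\bar O$ is nonzero.

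Now use \eqref{syz} for $K'$. We find pairs $\{w_1,w_2\}$ and $\{w_1,w_3\}$ with $p(w_1)\ne0$ and $p(w_2),p(w_3)$ independent, and such that
\[
w_3\otimes p(w_1)p(w_2)+w_2\otimes p(w_1)p(w_3)\in O\otimes\Sym^2\bar O .
\]
So $w_2,w_3\in O$, and $t$ is a multiple of each of them. Then $w_1t=0$, so $w_1\in O$, and $t$ is a multiple of $w_1$ as well. These are the three vertices.

Suppose next that $F=\{a_1,a_2,a_3\}$, and let $U_i$ be the lune opposite $a_i$. Then $\tU_i^\circ$ consists of the other two sets $\tU_j$ and one more vertex $w_i$. We have $w_i\equiv v_{a_i}$ modulo the other two lunes. Put $E=\Omega\setminus\bigcup\tU_i$. We show that $|E|\ge3$.

Otherwise, say $w_1=w_2=w$. This class kills $V_{U_1}$ and $V_{U_2}$. It does not lie in $V_{U_3}$, since $\tU_1^\circ$ is independent. So $wv_{a_3}\neq0$, and Lemma~\ref{thom}(ii) gives $wv_{a_3}=ww_3=t$. Hence all non-neighbors of $w$ lie in $\Omega$. They form a connected set containing $\tU_1$ and $\tU_2$, so they include a vertex $l\in E$. Thus $E=\{w,l\}$, and $w_3=w$ because $ww_3\ne0$. But then $w$ kills the independent set $\{l\}\cup\bigcup\tU_i$, which has $\dim O$ elements. This contradicts $wv_{a_3}\ne0$.

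So $|\Omega|\ge\dim O+2$. Relations supported in $\Omega$ miss $\tau'$, and the relations that miss $\tau'$ form a plane. Hence $|E|=3$, and every relation that misses $\tau'$ is supported in $\Omega$. It follows that $\lk\tau'\subseteq\Omega$. This circuit meets the three mutually non-adjacent sets $\tU_i$, so it contains $E$.

\emph{Step 2: the structure of $K'$.} By Lemma~\ref{support}, $t$ is the class of a surface spine $Z'$ of $K'$. Let $F'$ be its set of common neighbors. The set $\Omega$ is the complement of $Z'$ and has $\dim O+2$ elements.

For each lune $U$, exactly two vertices of $\Omega$ lie outside $\tU\cup\tU^\circ$. They lie on every circuit $\lk\tau'$, so they belong to $F'$, and $\tU,\tU^\circ$ are their sides. Any other vertex of $E=\Omega\setminus\bigcup\tU$ kills all lunes of $K$, so it lies in $F'$ by Lemma~\ref{thom}(iii). Thus $E\subseteq F'$ and $|E|=|F|$. Consecutive members of $E$ are either adjacent or the ends of one $\tU$.

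\emph{Step 3: a second polygon.} Fix a facet $\tau$ of $Z$. Let $H$ be the degree one part of $A/\Ann(v_\tau)$, with the form $(x,y)\mapsto v_\tau xy$. The circuit $\lk\tau$ is a polygon $C$ in $H$. Mark its vertices that lie in lunes.

Let $U$ be a lune with ends $a,c$, and let $a',c'$ be the ends of $\tU$. We add elements of $V_U$ to the classes $a',c'$ so that they multiply $V_U$ as $v_a,v_c$ do, and so that their product stays zero. There are two cases. The colors of $a,c$ differ if and only if $O=V_U\oplus V_{U^\circ}$, and the same criterion applies to $a',c'$.

If the colors differ, replace the $V_U$-components of $a',c'$ by those of $v_a,v_c$. By Lemma~\ref{thom}(i), both the old and the new components have product $t$. So the product of the two classes stays zero.

If the colors agree, $V_U+V_{U^\circ}$ is a hyperplane of $O$ that contains none of the four classes. We can therefore make $a'\equiv v_a$ and $c'\equiv v_c$ modulo $V_{U^\circ}$. If their pairing in $H$ is $1$, add $[\xi_a\cap U]$ to $a'$. This class kills $V_U$ and $V_{U^\circ}$, and its product with $v_c$ is $t$. So the product becomes zero in $H$, which is all we need.

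Corrections from different lunes do not interfere. Take the corrected classes of $E$ in their cyclic order, and insert the arc $U\cap\lk\tau$ between the ends of each $\tU$. The result is a polygon $C'$ in $H$ with the same marked vertices as $C$.

\emph{Step 4.} Switches of $C$ with unmarked poles come from switches of $K$ along $Z$. By Lemma~\ref{polygon} we may assume $C=C'$. This gives a bijection $a\mapsto a'$ from $F$ to $E$ that respects the cyclic orders and the lunes.

For the original class $a'$, the sum $v_a+a'$ has a lift consisting of vertices of the lunes with end $a$, and of lune vertices outside $\lk\tau$. The sum kills every other lune $U$. So this lift agrees on $N[U]$ with a relation. That relation misses a facet containing $\tau$, and is therefore zero. Consequently $v_a$ has a lift $X_a$ in $K'$ contained in $\{a'\}$ together with the sets $\tU$ with end $a'$.

If $a,c$ are not consecutive, then $X_aX_c\in J_{K'}$, so $\{a,c\}$ is pure. A triple in $F$ contains such a pair unless $|F|=3$. In that case every monomial of $X_{a_1}X_{a_2}X_{a_3}$ lies in $J_{K'}$. The Leibniz rule then gives $\partial_w(v_{a_1}v_{a_2}v_{a_3})=0$.
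\end{proof}

\begin{proof}[Proof of Proposition~\ref{along}]
We may assume that Lemma~\ref{match} does not apply, even after switches along $Z$. By Lemma~\ref{support}, $F$ then never contains a bad triple, and a pair crossed at $Z$ lies in no bad triple. If $|F|\le4$, there is at most one crossing, and Lemma~\ref{reduce} makes one of its two pairs pure.

So let $|F|\ge5$ and $\Theta_Z=\{0,\xi\}$, possibly with $\xi=0$. By Lemma~\ref{reduce}, an impure pair of non-consecutive vertices of $F$ lies in $\xi$. It admits only one nontrivial switch, and that switch lowers its length. The switched pair is pure, since otherwise switching back would lower the length again. We are done if $|F\cap\xi|\le3$.

A set $E\subseteq F\cap\xi$ with $|E|\ge3$ cuts the remaining vertices outside $Z$ into \emph{gaps}, each a side or empty. Call $E$ \emph{admissible} if the following hold.
\begin{enumerate}[(a)]
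\item Each vertex of a gap forms a pure pair with every vertex outside $Z$, the gap and its ends.
\item No two impure pairs within a gap and its ends cross at $Z$.
\end{enumerate}
The set $F\cap\xi$ is admissible, by the previous paragraph and Lemma~\ref{cross}. An admissible set with three elements proves the proposition. So it suffices to shrink an admissible $E$ with $|E|\ge4$.

Switches with poles in $E$ put the gaps in any cyclic order. They preserve admissibility by Lemma~\ref{safe}. For gaps $i$ and $j$, consider the sum of the classes in $\xi$ that lie strictly between them. By the definition of a switch, this sum is unchanged modulo $V_i+V_j$, where $V_i$ is the span of gap $i$. In particular, the class of a vertex of $E$ between gaps $i$ and $j$ is determined modulo $V_i+V_j$.

For four distinct gaps, write $ij\parallel kl$ if the vertex between $i,j$ and the vertex between $k,l$ form a pure pair, in an arrangement where both exist. By (a) and Lemma~\ref{lifts}, this does not depend on the arrangement. The relation has two properties.
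\begin{enumerate}[(1)]
\item If $ij\parallel kl$ fails, then $ik\parallel jl$. Indeed, switch the impure pair in the arrangement $i,j,\dots,k,l$.
\item If $ij\parallel kl$ and $jh\parallel kl$, then $ih\parallel kl$. Indeed, arrange $i,j,h$ consecutively and $k,l$ consecutively. Reverse $j,h$ by a switch, and apply Lemma~\ref{lifts}.
\end{enumerate}

By (2), each choice of $k,l$ gives an equivalence relation on the other gaps. Choose $k,l$ and an equivalence class $D$ with $|D|$ as large as possible. Suppose that some gap $i\ne k,l$ lies outside $D$. Then (1) gives $ki\parallel lj$ for all $j\in D$. So $D\cup\{l\}$ lies in one class for $k,i$, a contradiction.

Hence $ij\parallel kl$ for all $i,j$. Make the gaps $k$ and $l$ consecutive, and remove the vertex between them from $E$. The smaller set is admissible.
\end{proof}

\section{Cohomology isomorphisms}\label{s:iso}

\begin{prop}\label{all}
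Any two presentations $K,K'$ of $A$ are joined by switches.
\end{prop}

\begin{proof}
In the switch equivalence class of $K$, minimize first the number of bad triples and then the number of impure pairs. A bad triple would lie in the set $F$ of a spine, by Lemma~\ref{support}. Proposition~\ref{along} and \eqref{outside} would then lower the first number. So there is no bad triple.

Suppose that there is an impure pair. By Lemma~\ref{fix} and minimality, an impure pair crosses it at some spine $Z$, and $|F|\ge4$. Apply Proposition~\ref{along} to $Z$. By \eqref{outside}, there is still no bad triple, and the number of impure pairs not contained in $F$ has not grown. A pair in $F$ can be crossed only at $Z$. So Lemma~\ref{fix} now applies to each impure pair $\{a,c\}$ in $F$.

We can treat these pairs one after another. If $a,c$ are not consecutive, a nontrivial switch at $a,c$ reverses one side. No impure pair crosses $\{a,c\}$, so this creates no crossing of impure pairs. If $a,c$ are consecutive, the side opposite their lune is connected and misses their common link. We may then assume that $U_2$ lies in the lune, so that $Z$, $F$ and the cyclic order are unchanged. In the end $F$ contains no impure pair. The total number of impure pairs has dropped, a contradiction.

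Thus all pairs of $K$ are pure. By Lemmas~\ref{basic}(iii) and~\ref{lifts}, each $v_i$ has a lift $X_i$ in $K'$ such that $X_iX_j\in J_{K'}$ for all pairs $\{i,j\}$. The linear map $f\colon e_i\mapsto X_i$ sends $(J_K)_2$ onto $(J_{K'})_2$, since both are identified with $R$. The partial derivatives of $(J_{K'})_2$ span all linear forms, so $f$ is surjective. Both complexes have $\dim V+n$ vertices, so $f$ gives an isomorphism $\F[K]\to\F[K']$.

It remains to see that $f$ permutes the variables; compare \cite{BG}. The linear parts of the minimal primes are spanned by the complements of the facets. For $i\ne j$, some facet contains $j$ but not $i$. So the minimal nonzero intersections of these linear parts are the lines $\langle e_i\rangle$. Hence $f$ comes from an isomorphism $K\to K'$ that preserves the classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{cor}]
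Proposition~\ref{real} gives $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)$ is clear. Given a graded ring isomorphism, $M'$ is aspherical by Section~\ref{s:ring}. Propositions~\ref{all} and~\ref{real} then give (1) and the required homeomorphism.

Under the hypothesis of the corollary every switch is trivial. So the ring isomorphism comes from an isomorphism of the pairs $(K,\Theta)$, and hence from a weakly equivariant homeomorphism. Finally, a cut with $U_1,U_2\ne\emptyset$ has $\widetilde H_{n-3}(L)\ne0$. For $n\ge3$, the set $L$ then contains a pair, which forms an induced $4$-circuit with the poles.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} A. Bartels and W. L\"uck, \emph{The Borel Conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. (2) 175 (2012), 631--689.
\bibitem{Bo} F. Bosio, \emph{Two transformations of simple polytopes preserving moment-angle manifolds}, arXiv:1708.00399.
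\bibitem{BG} W. Bruns and J. Gubeladze, \emph{Combinatorial invariance of Stanley--Reisner rings}, Georgian Math. J. 3 (1996), 315--318.
\bibitem{BEMPP} V. M. Buchstaber, N. Yu. Erokhovets, M. Masuda, T. E. Panov and S. Park, \emph{Cohomological rigidity of manifolds defined by 3-dimensional polytopes}, Russian Math. Surveys 72 (2017), 199--256.
\bibitem{CC} L. Cai and S. Choi, \emph{Integral cohomology groups of real toric manifolds and small covers}, Mosc. Math. J. 21 (2021).
\bibitem{CL} X. Cao and Z. L\"u, \emph{Cohomological rigidity and the number of homeomorphism types for small covers over prisms}, Topology Appl. 158 (2011), 813--834.
\bibitem{Ch} S. Choi, \emph{Symplectic small covers in dimension four}, arXiv:2605.01275.
\bibitem{CMO} S. Choi, M. Masuda and S. Oum, \emph{Classification of real Bott manifolds and acyclic digraphs}, arXiv:1006.4658.
\bibitem{CMS} S. Choi, M. Masuda and D. Y. Suh, \emph{Rigidity problems in toric topology, a survey}, arXiv:1102.1359.
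\bibitem{Da} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.
\bibitem{DJ} M. W. Davis and T. Januszkiewicz, \emph{Convex polytopes, Coxeter orbifolds and torus actions}, Duke Math. J. 62 (1991), 417--451.
\bibitem{DJS} M. Davis, T. Januszkiewicz and R. Scott, \emph{Nonpositive curvature of blow-ups}, Selecta Math. 4 (1998), 491--547.
\bibitem{FMW} F. Fan, J. Ma and X. Wang, \emph{Cohomological rigidity of manifolds with torus actions: I}, arXiv:2004.03362.
\bibitem{FGIL} X. Fu, T. Gong, S. O. Ivanov and Y. Li, \emph{Cohomological non-rigidity of toric manifolds}, arXiv:2609.39707.
\bibitem{KM} Y. Kamishima and M. Masuda, \emph{Cohomological rigidity of real Bott manifolds}, Algebr. Geom. Topol. 9 (2009), 2479--2502.
\bibitem{Ma} M. Masuda, \emph{Cohomological non-rigidity of generalized real Bott manifolds of height 2}, arXiv:0809.2215.
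\bibitem{St} R. P. Stanley, \emph{Combinatorics and commutative algebra}, 2nd ed., Birkh\"auser, 1996.
\end{thebibliography}
\end{document}
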